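\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\tp}{{\mathbb T}{\mathbb P}}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\PL}{\mathcal R}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\ext}{{\textstyle\bigwedge}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Griff}{\operatorname{Griff}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\AJ}{\operatorname{AJ}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\GL}{\operatorname{GL}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
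\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Tropical Griffiths groups and the eigenwave}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the cycles of a smooth projective tropical variety, or of a tropical abelian variety, up to algebraic equivalence with rational coefficients. The eigenwave turns tropical cohomology into a complex over the exterior algebra of the $\Q$-vector space $\R$. The Griffiths group is read off from the cohomology of this complex by dividing out the classes that come from positive definite period relations.

It follows that homological and algebraic equivalence agree on varieties with rational vertices, while in general the Griffiths group can be uncountable. It has rank $5050$ for a generic tropical quintic threefold dual to a star triangulation. For the generic principally polarized tropical abelian variety of dimension $g$ it is non-zero exactly when $g+2$ is a sum of two or more consecutive integers greater than $1$.
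\end{abstract}

\maketitle

\section{Straight cycles and the eigenwave complex}
This section fixes the setting and states the main theorem. Tropical manifolds, their homology and the eigenwave are those of Mikhalkin and Zharkov \cite{MZ}. All cycles and (co)homology groups have rational coefficients. All tensor, exterior and symmetric powers are taken over $\Q$, even when they are applied to $\R$.

\subsection{Functions and cycles}
Let $X$ be a compact polyhedral tropical manifold of dimension $n$. Near a point $x$ it is a product $\Sigma_x\times\T^r$, where $\Sigma_x$ is the support of a Bergman fan and $x=(0,-\infty)$. We denote by $\A\subset\PL$ the sheaves of continuous real functions whose germ at every $x$ is pulled back from an affine, respectively piecewise affine, function on $\Sigma_x$ with rational slopes.

Let $\ZZ^p$ be the sheaf of straight cycles of codimension $p\ge1$, and put $Z^p(X)=\ZZ^p(X)$. As in \cite{MZ}, cycles are regular at infinity: a germ at $x$ is pulled back from a rational balanced fan in $\Sigma_x$. A cycle $Z\in Z^p(X)$ has a class $[Z]\in H_{n-p,n-p}(X)$.

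For sections $f$ of $\PL$ and $Z$ of $\ZZ^p$ we write $f\cdot Z$ for the corner locus of $f$ on $Z$. The cycle $f_1\cdots f_k\cdot Z$ is multilinear and symmetric in the $f_i$, and it vanishes if one of them is affine \cite{AR}.

Let $B$ be a compact connected smooth tropical curve and $b\in B$ a mobile point. Choose a function $h_b$ near $b$ with $h_b\cdot B=b$. The \emph{fiber} of $W\in Z^p(X\times B)$ over $b$ is $W_b=h_b\cdot W\in Z^p(X)$.

\begin{definition}[cf. \cite{MR}, \cite{Zh}]
A cycle is \emph{algebraically trivial} if it is a sum of differences $W_b-W_{b'}$, for various $B$ and $W$. It is \emph{rationally trivial} if one can take $B=\tp^1$. The \emph{Griffiths group} $\Griff^p(X)$ is the group of cycles $Z\in Z^p(X)$ with $[Z]=0$, modulo algebraically trivial cycles.
\end{definition}

\subsection{The eigenwave complex}
Write $H^{a,b}=H^b(X;\F^a)$ and $H=\bigoplus H^{a,b}$. The transpose of the cap product with the eigenwave is a map
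$$\phi:H^{a,b}\to\R\otimes H^{a-1,b+1}.$$
Thus $\phi=\sum\gamma_i\otimes N_i$, where the $\gamma_i\in\R$ are linearly independent over $\Q$ and the $N_i$ are rational operators. Let
$$\Lambda=\ext^\bullet\,\R=\Q\oplus\R\oplus\ext^2\R\oplus\cdots.$$
We extend $\phi$ to $\Lambda\otimes H$ by $\phi(\lambda\otimes\alpha)=\sum(\lambda\wedge\gamma_i)\otimes N_i\alpha$. This extension has square zero, that is, the $N_i$ commute (see Section \ref{sec:model}).

\begin{definition}
We call $(\Lambda\otimes H,\phi)$ the \emph{eigenwave complex}. We denote by $K^{a,b}_k$ the cohomology of
$$\Lambda^{k-1}\otimes H^{a+1,b-1}\longrightarrow\Lambda^k\otimes H^{a,b}\longrightarrow\Lambda^{k+1}\otimes H^{a-1,b+1}.$$
The sum $K^{a,b}=\bigoplus_kK^{a,b}_k$ is a graded $\Lambda$-module.
\end{definition}

\begin{definition}\label{def:polarized}
Elements $\xi_1,\dots,\xi_g$ of a $\Lambda$-module $V$ form a \emph{polarized system} if there is a real symmetric positive definite matrix $(q_{ij})$ with
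$$\sum_j q_{ij}\wedge\xi_j=0\qquad\text{for } i=1,\dots,g.$$
We denote by $V^+$ the $\Q$-span of the members of all polarized systems.
\end{definition}

The passage from $V$ to $V^+$ commutes with direct sums. If $V$ is graded then so is $V^+$. Since $|t|\wedge t=0$ for $t\in\R$, we always have
\begin{equation}\label{eq:decomposable}
\R\wedge V\subset V^+.
\end{equation}

\subsection{The main theorem}
The sequence $0\to\R\to\A\to\F^1\to0$ assigns a Chern class in $H^{1,1}$ to every element of $H^1(X;\A)$.

\begin{definition}
We say that $X$ is \emph{Lefschetz} if one of these Chern classes $L$ satisfies the hard Lefschetz theorem: $L^{n-a-b}:H^{a,b}\to H^{n-b,n-a}$ is bijective for $a+b\le n$.
\end{definition}

\begin{example}
Smooth projective tropical varieties are Lefschetz by a theorem of Amini and Piquerez \cite{AP1}. Their vertices need not be rational. Indeed, $H$ and $L$ depend only on the combinatorial type and the slopes, and these persist when the vertices are moved to suitable nearby rational points.
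\end{example}

\begin{example}\label{ex:torus}
Let $X=\R^g/Q\Z^g$ with $Q=(q_{ij})$ symmetric and positive definite. Then $H$ is the exterior algebra on classes $x_i\in H^{1,0}$ and $y_i\in H^{0,1}$, and the theta bundle has the Lefschetz class $L=\sum x_iy_i$. Up to signs depending on the bidegree, $\phi$ is the derivation with
$$\phi(x_i)=\sum_jq_{ij}\otimes y_j,\qquad\phi(y_i)=0.$$
In particular $y_1,\dots,y_g$ is a polarized system in $K^{0,1}_0$. Every tropical abelian variety is isogenous to such an $X$, and hence is Lefschetz.
\end{example}

\begin{theorem}\label{thm:main}
Let $X$ be Lefschetz. Then for every $p\ge1$
$$\Griff^p(X)\;\cong\;\bigoplus_{s=1}^p\ K^{p-s,p}_s\Big/\ \R\wedge\bigl(K^{p-s,p}_{s-1}\bigr)^+.$$
\end{theorem}

The proof is completed in Section \ref{sec:reduction}. Its central step is Theorem \ref{thm:criterion}, a criterion for algebraic triviality which holds on every compact polyhedral tropical manifold. Corollary \ref{cor:finite} restates the answer in terms of finite-dimensional spaces, and Sections \ref{sec:jacobians} and \ref{sec:abelian} evaluate it.

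\begin{remark}
Earlier work gave obstructions to tropical algebraic equivalence. Zharkov \cite{Zh} showed that the Ceresa cycle of a generic curve of type $K_4$ is not algebraically trivial, and Ritter \cite{Ri} extended this to other graphs. Amini, Corey and Monin \cite{ACM} constructed Abel--Jacobi maps and derived an obstruction on any compact tropical variety. Corradini \cite{Co} proved that algebraically trivial cycles are smash-nilpotent. Zero-cycles modulo rational equivalence are studied in \cite{SS} and \cite{Mu}, and higher Abel--Jacobi invariants were proposed in \cite{Ra}. The image of $Z\mapsto[Z]$ is the subject of the tropical Hodge conjecture, see \cite{JRS} and \cite{AP2}. Theorem \ref{thm:main} concerns the kernel.
\end{remark}

\begin{remark}
The eigenwave complex has the same shape as the Koszul complexes which carry infinitesimal invariants of normal functions, see Green \cite{Gr} and Nori \cite{No}. The space $\R$ takes the place of the cotangent space of the base. Over $\mathbb C$ such complexes supply invariants of cycles. Here, together with Definition \ref{def:polarized}, they compute the whole group.
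\end{remark}

\section{The refined cycle class}
In this preparatory section we attach to a cycle a class that remembers its position. The construction is modelled on Bloch's formula for Chow groups \cite{Bl}. A different tropical version of Milnor $K$-theory, for varieties over trivially valued fields, is in \cite{Mi}.

\subsection{Piecewise polynomial forms}
The definitions of this subsection and the next are local and do not need compactness.

\begin{definition}
The sheaf $\E^{i,j}$ is the quotient of $\ext^i\A\otimes\Sym^j\PL$ by the sections that vanish on a dense open set. We put $\K^p=\E^{p,0}$ and $\K=\bigoplus\K^p$. The inclusion $\A\subset\PL$ induces the Koszul differential $\partial:\E^{i,j}\to\E^{i-1,j+1}$.
\end{definition}

Let us describe the stalks. A germ of a function at $x$ is the sum of a constant and a conewise linear function on $\Sigma_x$. Let $\Sigma$ be a unimodular fan with support $\Sigma_x$. For a ray $\rho$ let $e_\rho$ be its primitive vector, and let $u_\rho$ be the conewise linear function equal to $1$ at $e_\rho$ and to $0$ on the other rays. Put
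$$E(\Sigma)=\bigoplus_m\F^\bullet(\sigma_m)\,m.$$
Here $m$ runs over the monomials in the $u_\rho$ whose rays span a cone $\sigma_m\in\Sigma$. By the definition of $\F^\bullet$, this is the algebra generated by the constant forms and the $u_\rho$, modulo the elements that vanish on every maximal cone. Hence
\begin{equation}\label{eq:stalk}
\E_x=\Lambda\otimes\Sym^\bullet\R\otimes\varinjlim_\Sigma E(\Sigma),\qquad\K_x=\Lambda\otimes\F^\bullet(x).
\end{equation}
The constants make $\K$ a sheaf of $\Lambda$-algebras, and $\K^p/(\R\wedge\K^{p-1})=\F^p$.

\subsection{Local exactness}
We use two duality theorems.
\begin{itemize}
\item[(D1)] On a tropical manifold of dimension $n$, contraction with the fundamental cycle identifies $\F^i[n]$ with the Verdier dual of $\F^{n-i}$ \cite{GS1}, see also \cite{JRS}.
\item[(D2)] Let $\Sigma$ be a unimodular fan with Bergman support. Let $A^\bullet(\Sigma)$ be its ring of piecewise polynomials modulo the ideal generated by linear functions. Then $f_1\cdots f_p\mapsto f_1\cdots f_p\cdot\Sigma$ is a well-defined bijection from $A^p(\Sigma)$ onto the balanced weights on the cones of codimension $p$ \cite{GS2}, see also \cite{Fr}.
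\end{itemize}
By (D2) and \eqref{eq:stalk}, corner loci define a map of sheaves $\E^{0,p}\to\ZZ^p$. The next statement is close to the computation of the cohomology of compactified Bergman fans in \cite[Theorem 1.1]{AP1}.

\begin{proposition}\label{prop:exact}
The sequence
\begin{equation}\label{eq:resolution}
0\to\K^p\to\E^{p-1,1}\to\cdots\to\E^{0,p}\to\ZZ^p\to0
\end{equation}
is exact.
\end{proposition}
\begin{proof}
The Koszul complex $\Lambda\otimes\Sym^\bullet\R$ has cohomology $\Q$. So it is enough to treat the part $E^{p,0}\to\cdots\to E^{0,p}$ of $E(\Sigma)$. The last cokernel is $A^p(\Sigma)$. In view of (D2), it remains to prove exactness at $E^{p-j,j}$ for $j<p$.

Let $d=\dim\Sigma$. By (D1) for the open star of a cone $\sigma$, the cellular complex
$$0\to\F^i(\sigma)\to\bigoplus_{\tau\supset\sigma,\ \dim\tau=d}\F_{d-i}(\tau)\to\bigoplus_{\tau\supset\sigma,\ \dim\tau=d-1}\F_{d-i}(\tau)\to\cdots$$
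is exact. Summing over the monomials of degree $j$, we resolve $E^{p-j,j}$ by the spaces
$$D^{j,c}=\bigoplus_{\dim\tau=d-c}\F_{d-p+j}(\tau)\otimes\Q[u_\rho:\rho\subset\tau]_j,\qquad c\ge0.$$
On a maximal cone the differential $\partial$ becomes, up to a sign depending on $j$, multiplication by $\sum_{\rho\subset\tau}e_\rho\otimes u_\rho$. This multiplication is defined for every $\tau$ and commutes with the cellular boundary. Thus $D^{j,c}$ is a double complex with the same cohomology as $E^{p-\bullet,\bullet}$.

Fix $\tau$ and choose a complement to its span $T_\tau$. This gives a splitting $\F_\bullet(\tau)=\ext^\bullet T_\tau\otimes G_\tau$ with $G_\tau$ non-negatively graded. The $\tau$-summand of $D^{\bullet,c}$ is then a strand of the Koszul complex of the variables $u_\rho$, tensored with $G_\tau$. Its cohomology lies in polynomial degree $j=0$ and is divisible by the top exterior power of $T_\tau$. So it vanishes unless $\dim\tau\le d-p$, that is, unless $c\ge p$. Hence the double complex has no cohomology in total degree less than $p$.
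\end{proof}

A section of $\E^{i,j}$ that vanishes on a polyhedron vanishes on its faces. Therefore \eqref{eq:resolution} is functorial for a projection $X\times Y\to X$, and for the inclusion of the fiber $X\times y$ over a mobile point. For the inclusion of $X\times b$ in $X\times B$ the induced map on cycles is $W\mapsto W_b$, because
\begin{equation}\label{eq:fiber}
h_b\cdot f_1\cdots f_p\cdot(X\times B)=f_1\cdots f_p\cdot(X\times b).
\end{equation}

\subsection{Softness}
From now on $X$ is compact again. The sheaf $\PL$ is closed under $\max$ and $\min$, so every point carries non-negative bump functions $\beta$ of arbitrarily small support. Truncations of the form $\min(f,N\beta)$, with $f\ge0$ and $N$ large, give two consequences. Every germ of $\PL$ extends to a global function. And every global function is a linear combination of non-negative ones, each supported in a member of a given open cover.

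\begin{lemma}\label{lem:coordinates}
Given $f_1,\dots,f_k\in\PL(X)$ and a finite open cover of $X$, there are finitely many non-negative functions $u_\rho\in\PL(X)$ with the following properties.
\begin{itemize}
\item Their $\Q$-span contains all the $f_i$.
\item Each $u_\rho$ is supported in a member of the cover.
\item Near every point of some dense open set the $u_\rho$ are affine, and those which are not identically zero are linearly independent over $\Q$.
\end{itemize}
\end{lemma}
\begin{proof}
We may assume that each $f_i$ is non-negative and supported in a member of the cover. Consider $F=(f_1,\dots,f_k):X\to\R^k_{\ge0}$. Write $X$ as a finite union of $n$-dimensional polyhedra $\Delta$ on which $F$ is affine. Let $S_\Delta$ be the smallest rational linear subspace containing $F(\Delta)$. Choose a rational simplicial subdivision of the orthant in which every $S_\Delta\cap\R^k_{\ge0}$ is a union of cones. For a ray $\rho$ of this subdivision let $u_\rho$ be the composition of $F$ with the conewise linear function attached to $\rho$.

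The first property is clear. If the $i$-th coordinate of $e_\rho$ is positive, then $u_\rho$ is bounded by a multiple of $f_i$. This gives the second.

The open subsets of the polyhedra $\Delta$ that are mapped into the relative interior of a single cone $\tau$ have dense union. On such a subset the non-zero functions are the $u_\rho$ with $\rho\subset\tau$, and $\tau\subset S_\Delta$. A rational relation among them would put $F(\Delta)$ in a proper rational subspace of the span of $\tau$. This contradicts the choice of $S_\Delta$.
\end{proof}

\begin{proposition}\label{prop:soft}
For $j\ge1$ the sheaf $\E^{i,j}$ is soft. The space $\E^{0,j}(X)$ is spanned by products of global functions.
\end{proposition}
\begin{proof}
Let $C\subset X$ be closed, and let $e$ be a section defined near the closure of an open set $U\supset C$. By compactness, finitely many global sections of $\PL$ suffice to write the symmetric factors of all germs of $e$ on $U$. Apply Lemma \ref{lem:coordinates} to them and to the cover $\{U,X\smallsetminus C\}$. Locally on $U$ we then have $e=\sum_m\omega_m\,m$, where $m$ runs over the monomials of degree $j$ in the $u_\rho$ and $\omega_m$ is a section of $\ext^i\A$.

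By linear independence, $e$ determines each term $\omega_m\,m$ on a dense open set, and hence as a section of $\E^{i,j}$. So these terms glue to sections $e_m$ over $U$. Since $j\ge1$, each $e_m$ either has compact support in $U$ or vanishes near $C$. The sum of those of the first kind extends by zero to $X$ and agrees with $e$ near $C$.

Now let $i=0$ and $U=X$. Then $e_m=cm$ for a locally constant rational-valued function $c$ on the support of $m$. Let $S$ be a level set of $c$, and write $m=u_\rho m'$. Choose $\beta\in\PL(X)$, $\beta\ge0$, which exceeds $u_\rho$ on $S$ and vanishes near the other level sets. The product $\min(u_\rho,\beta)\,m'$ equals $m$ near $S$ and is zero elsewhere. So $e_m$ is a combination of such products.
\end{proof}

\subsection{The class of a cycle}
The connecting maps of \eqref{eq:resolution} define the \emph{refined cycle class}
$$\cl:Z^p(X)\to H^p(X;\K^p).$$

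\begin{proposition}\label{prop:class}
The map $\cl$ has the following properties.
\begin{enumerate}
\item It is surjective, and every cycle in its kernel is rationally trivial.
\item For $W\in Z^p(X\times B)$ the restriction of $\cl(W)$ to $X\times b$ is $\cl(W_b)$.
\item The image of $\cl(Z)$ in $H^{p,p}$ is Poincar\'e dual to $[Z]$, up to a non-zero factor depending only on $n$ and $p$.
\end{enumerate}
\end{proposition}
\begin{proof}
By Propositions \ref{prop:exact} and \ref{prop:soft}, the group $H^p(X;\K^p)$ is the cokernel of $\E^{0,p}(X)\to Z^p(X)$. Moreover the kernel of $\cl$ is spanned by cycles $f\cdot Z$ with $f\in\PL(X)$. Let $t$ be the coordinate on $\tp^1$. The family $\max(f,t)\cdot(Z\times\tp^1)$ has fiber $f\cdot Z$ for $t\ll0$ and is empty for $t\gg0$. This proves (1). Statement (2) follows from \eqref{eq:fiber}.

For (3), let $S$ be the support of $Z$. The image of $\cl(Z)$ comes from a class $c(Z)\in H^p_S(X;\F^p)$ whose construction is local. By (D1) this group consists of the top-dimensional cycles on $S$ with coefficients in $\F_{n-p}$. So we may compare $c(Z)$ with $[Z]$ near a generic point of $S$. There $X=\R^{n-p}\times\Sigma$, where $\Sigma$ is a smooth fan of dimension $p$, and $Z$ is a multiple of the pull-back of the origin. For $y\in\Sigma$ let $\kappa(y)$ be the degree of $c(y)$ in $H^p_c(\Sigma;\F^p)=\Q$. We have to show that $\kappa(0)$ is non-zero and depends only on $p$.

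Let $D\subset\Sigma\times\Sigma$ be the diagonal. By (D2), both $D$ and $\Sigma\times y$ are locally cut out by piecewise polynomials, the latter by one pulled back from the second factor. Since corner loci commute, the pull-back of $D$ to $\Sigma\times y$ is the point $y$ with weight one. The class $c(D)$ has proper support over the second factor. Taking its component with forms along the first factor, we get a section of the constant sheaf $H^p_c(\Sigma;\F^p)$ on $\Sigma$. Its value at $y$ is $\kappa(y)$. Thus $\kappa$ is constant and equals its value for a point of $\R^p$.

If this value were zero, the composition $Z^p(X)\to H^p(X;\K^p)\to H^{p,p}=\Q$ would vanish for $X=(\tp^1)^p$. But the first map is onto by (1), and the second is onto because $p=\dim X$.
\end{proof}

\section{Families over tropical curves}
We now determine how the refined class can vary in a family. The groups $G^k=H^p(X;\K^k)$ form a graded $\Lambda$-module, so Definition \ref{def:polarized} applies to them.

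\begin{theorem}\label{thm:criterion}
Let $X$ be any compact polyhedral tropical manifold. A cycle $Z\in Z^p(X)$ is algebraically trivial if and only if
$$\cl(Z)\in\R\wedge H^p(X;\K^{p-1})^+.$$
\end{theorem}

\subsection{Variation of the class}
Let $B$ be a compact connected smooth tropical curve. By a $1$-form on $B$ we mean a global section of $\F^1_B$.

\begin{lemma}\label{lem:variation}
For every $W\in Z^p(X\times B)$ there are $1$-forms $\omega_j$ on $B$ and classes $\xi_j\in G^{p-1}$ such that
\begin{equation}\label{eq:periods}
\sum_j\Bigl(\int_\gamma\omega_j\Bigr)\wedge\xi_j=0\quad\text{for every loop }\gamma\subset B,
\end{equation}
and, for all mobile points $b,b'$,
\begin{equation}\label{eq:variation}
\cl(W_b)-\cl(W_{b'})=\sum_j\Bigl(\int_{b'}^b\omega_j\Bigr)\wedge\xi_j.
\end{equation}
Conversely, for any $\omega_j$ and $\xi_j$ satisfying \eqref{eq:periods} there is a cycle $W$ satisfying \eqref{eq:variation}.
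\end{lemma}
\begin{proof}
Let $\pi:X\times B\to B$ be the projection and $\mathcal G=R^p\pi_*\K^p$. For $b\in B$ choose affine germs $t_i$ whose differentials are a basis of $\F^1_B(b)$. Since $\F^2_B=0$, formula \eqref{eq:stalk} gives
$$\K^p_{X\times B}\big|_{X\times b}=\K^p_X\oplus\bigoplus_it_i\wedge\K^{p-1}_X.$$
By proper base change, $\mathcal G_b=G^p\oplus\bigoplus t_i\wedge G^{p-1}$. So the natural maps identify $\mathcal G$ with the push-out of the extension
$$0\to\R\otimes G^{p-1}\to\A_B\otimes G^{p-1}\to\F^1_B\otimes G^{p-1}\to0$$
along the product $\R\otimes G^{p-1}\to G^p$.

The connecting map of $0\to\R\to\A_B\to\F^1_B\to0$ sends a form to its periods. Hence $\sum\omega_j\otimes\xi_j$ lifts to a global section of $\mathcal G$ exactly when \eqref{eq:periods} holds. Locally such a lift is $\eta+\sum t_j\wedge\xi_j$ with $dt_j=\omega_j$. Its pull-back to the fiber over $b$ is $\eta+\sum t_j(b)\wedge\xi_j\in G^p$.

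By Proposition \ref{prop:class}(2), the section of $\mathcal G$ defined by $\cl(W)$ pulls back to $\cl(W_b)$. This proves the first statement. For the converse we note that both maps
$$Z^p(X\times B)\to H^p(X\times B;\K^p)\to H^0(B;\mathcal G)$$
are onto. For the first this is Proposition \ref{prop:class}(1). For the second it follows from the Leray spectral sequence, since $\dim B=1$.
\end{proof}

\subsection{Period matrices}
It remains to see which systems of relations \eqref{eq:periods} occur.

\begin{lemma}\label{lem:curve}
Let $Q$ be a real symmetric positive definite $g\times g$ matrix. There is a compact connected smooth tropical curve $B$ with $1$-forms $\omega=(\omega_1,\dots,\omega_g)$ such that the periods of $\omega$ lie in $Q\Z^g$, and the vectors $\int_{b'}^b\omega$ generate the group $\R^g$.
\end{lemma}
\begin{proof}
Consider the theta function $\max_{m\in\Z^g}\bigl(m\cdot x-\frac12\,m\cdot Qm\bigr)$ of \cite{MZ0}. Its domains of linearity are compact polytopes with rational slopes, and they form a tiling of $\R^g$ invariant under $Q\Z^g$. The $1$-skeleton of the tiling is connected. It is balanced when each edge is weighted by the normalized volume of the dual Delaunay cell, a positive integer.

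Take the quotient of the $1$-skeleton by $Q\Z^g$, and replace each edge of weight $w$ by $w$ parallel copies of the same lattice length. The result is a metric graph $B$ without leaves, that is, a smooth tropical curve. By balancing, the differentials of the coordinates are $1$-forms on $B$. Their periods lie in $Q\Z^g$. Two points of an edge with direction $v$ give any sufficiently small real multiple of $v$, and the edges of a tile span $\R^g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Let $W\in Z^p(X\times B)$. In Lemma \ref{lem:variation} we may take for the $\omega_j$ any basis of $1$-forms. Choose a basis of loops $\gamma_j$, and let $\omega_j$ be the unit flow along $\gamma_j$. The period matrix $\int_{\gamma_i}\omega_j$ is then symmetric and positive definite \cite{MZ0}. So \eqref{eq:periods} says that the $\xi_j$ form a polarized system, and \eqref{eq:variation} gives $\cl(W_b-W_{b'})\in\R\wedge(G^{p-1})^+$.

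Conversely, let $\xi_1,\dots,\xi_g\in G^{p-1}$ be a polarized system with matrix $Q$. The curve and the forms of Lemma \ref{lem:curve} satisfy \eqref{eq:periods}. By Lemma \ref{lem:variation}, every class $\sum t_j\wedge\xi_j$ with $t_j\in\R$ is the class of an algebraically trivial cycle. By Proposition \ref{prop:class}(1), two cycles with the same refined class are rationally, hence algebraically, equivalent.
\end{proof}

\section{Reduction to the eigenwave}\label{sec:reduction}

\subsection{A small model}\label{sec:model}
Fix a triangulation of $X$ compatible with its faces, order the vertices, and choose a point $x_\sigma$ inside each simplex. The sheaf $\K$ is constant along open simplices. Its cohomology is therefore computed by the cochains
$$C^b(\K)=\bigoplus_{\dim\sigma=b}\K_{x_\sigma}=\Lambda\otimes C^b(\F^\bullet).$$
For a face $\sigma$ of $\tau$ the restriction map is the homomorphism of $\Lambda$-algebras that sends $\omega\in\F^1(x_\sigma)$ to $\omega+\omega(x_\tau-x_\sigma)$. So the coboundary is a sum $\delta_0+\delta_1+\cdots$ of $\Lambda$-linear maps. Here $\delta_k$ raises the degree in $\Lambda$ by $k$ and lowers the degree of forms by $k$, and $\delta_0$ is the coboundary of tropical cohomology.

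Choose a contraction of $(C^\bullet(\F^\bullet),\delta_0)$ onto $H$. The perturbation $\delta_1+\delta_2+\cdots$ lowers the degree of forms, so the homological perturbation lemma applies. It gives a $\Lambda$-linear homotopy equivalence of $C^\bullet(\K)$ with a complex
\begin{equation}\label{eq:model}
(\Lambda\otimes H,\ d=d_1+\cdots+d_n),\qquad d_k:H^{a,b}\to\Lambda^k\otimes H^{a-k,b+1}.
\end{equation}

The map $d_1$ is induced by $\delta_1$. In other words it is the connecting map of
\begin{equation}\label{eq:extension}
0\to\R\otimes\F^{a-1}\to\K^a/(\Lambda^2\wedge\K^{a-2})\to\F^a\to0.
\end{equation}
To compute it, lift a cocycle $\alpha$ using on each simplex the affine functions that vanish at its first vertex. If that vertex is sedentary we use a nearby mobile point instead, as in \cite[\S5.1]{MZ}. The coboundary of the lift takes the value $-\iota_{v_1-v_0}\,\alpha(v_1\dots v_{b+1})$ on the simplex $v_0\dots v_{b+1}$. Hence $d_1=-\phi$. In particular $\phi^2=0$ on $\Lambda\otimes H$.

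\subsection{Removing the higher terms}
The next proof adapts Deligne's degeneration argument \cite{De}.

\begin{proposition}\label{prop:formal}
If $X$ is Lefschetz, there are isomorphisms
$$H^b(X;\K^p)\cong\bigoplus_{k=0}^pK^{p-k,b}_k$$
compatible with multiplication by $\Lambda$. They are induced by a $\Lambda$-linear homotopy equivalence which modulo $\Lambda^{>0}$ induces the identity of $H$.
\end{proposition}
\begin{proof}
Represent the Lefschetz class by a $1$-cocycle with values in $\A=\K^1$. The cup product on the right with this cocycle is $\Lambda$-linear and commutes with the coboundary. It transfers to an operator $L+L_1+L_2+\cdots$ on \eqref{eq:model} that commutes with $d$. Here $L_k\in\Lambda^k\otimes\End H$, and $L$ is the Lefschetz operator up to signs depending on the bidegree.

By hard Lefschetz, $L$ is the raising operator of an action of $\mathfrak{sl}_2$ on $H$ in which $H^{a,b}$ has weight $a+b-n$. In the induced representation on $\Lambda^k\otimes\End H$ the element $d_k$ has weight $1-k$. The element $d_1$ has weight zero and commutes with $L$, so it is invariant.

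Let $k\ge2$ and suppose that $d_i=0$ for $1<i<k$. In degree $k$ the commutation relation reads
$$Ld_k-d_kL=d_1L_{k-1}-L_{k-1}d_1.$$
Consider the cokernel of the equivariant map
$$\Lambda^{k-1}\otimes\End H\to\Lambda^k\otimes\End H,\qquad h\mapsto d_1h-hd_1.$$
It is a sum of finite-dimensional representations. The class of $d_k$ in it has negative weight and is killed by the raising operator, so it is zero. Thus $d_k=d_1h-hd_1$, and we may assume that $h$ maps $H^{a,b}$ to $\Lambda^{k-1}\otimes H^{a-k+1,b}$. Conjugation by $1+h$ removes $d_k$ and changes neither $L$ nor the $d_i$ with $i<k$. After finitely many steps $d=d_1=-\phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:formal},
$$H^p(X;\K^p)\cong\bigoplus_{s=0}^pK^{p-s,p}_s,\qquad H^p(X;\K^{p-1})\cong\bigoplus_{s=1}^pK^{p-s,p}_{s-1},$$
and multiplication by $\R$ preserves $s$. By Proposition \ref{prop:class}, the classes of homologically trivial cycles fill exactly the summands with $s\ge1$. Now apply Theorem \ref{thm:criterion}.
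\end{proof}

\subsection{The finite-dimensional form}
Let $\Gamma\subset\R$ be a non-zero finite-dimensional $\Q$-subspace with $\phi(H)\subset\Gamma\otimes H$. Define $M^{a,b}_k$ in the same way as $K^{a,b}_k$, with $\ext^\bullet\Gamma$ in place of $\Lambda$. These spaces are finite-dimensional. Define their subspaces $(M^{a,b}_k)^+$ using positive definite matrices with entries in $\Gamma$.

\begin{corollary}\label{cor:finite}
Let $X$ be Lefschetz. Then
$$\Griff^p(X)\cong\bigoplus_{s=1}^p\frac{M^{p-s,p}_s}{\Gamma\wedge(M^{p-s,p}_{s-1})^+}\ \oplus\ \bigoplus_{s=1}^p(\R/\Gamma)\otimes\frac{M^{p-s,p}_{s-1}}{(M^{p-s,p}_{s-1})^+}.$$
In particular $\Griff^p(X)$ is either finite-dimensional or uncountable.
\end{corollary}
\begin{proof}
We drop the upper indices. Choose a splitting $\R=\Gamma\oplus\Gamma'$. Then
$$K=\ext^\bullet\Gamma'\otimes M=M\oplus(\Gamma'\wedge K),$$
and the second summand lies in $K^+$ by \eqref{eq:decomposable}.

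We claim that $K^+\cap M=M^+$. An element $\xi\in K^+\cap M$ is a combination of the members of a single polarized system, since systems can be concatenated. Let $Q$ be its matrix. As $\Gamma$ is dense in $\R$, there is a $\Q$-linear retraction $\R\to\Gamma$ which moves the entries of $Q$ so little that $Q$ stays positive definite. The induced retraction $K\to M$ fixes $\xi$ and takes the system to a polarized system in $M$. This proves the claim.

Since $\Gamma\wedge M\subset M^+$, we obtain
$$\R\wedge K^+=(\Gamma\wedge M^+)\oplus(\Gamma'\otimes M^+)\oplus(\ext^{\ge2}\Gamma'\otimes M),$$
and Theorem \ref{thm:main} gives the formula.
\end{proof}

\begin{corollary}\label{cor:rational}
On a smooth projective tropical variety with rational vertices every homologically trivial cycle is algebraically trivial.
\end{corollary}
\begin{proof}
The eigenwave is rational, so we may take $\Gamma=\Q$. Then $M^{a,b}_k=0$ for $k\ge2$, and $M^{a,b}_1$ is the cokernel of $\phi:H^{a+1,b-1}\to H^{a,b}$. For $a<b$ this cokernel vanishes, because $\phi^{b-a}:H^{b,a}\to H^{a,b}$ is an isomorphism. The latter was conjectured in \cite{MZ}, proved there for realizable varieties, and proved for projective ones in \cite{AP1}. So for $a<b$ every $\xi\in M^{a,b}_0$ satisfies $1\wedge\xi=0$, and all summands in Corollary \ref{cor:finite} vanish.
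\end{proof}

This applies in particular to smooth projective tropical limits of one-parameter algebraic families. Non-torsion classes in the Griffiths group appear only when the periods are incommensurable.

\section{Intermediate Jacobians}\label{sec:jacobians}

\subsection{The Abel--Jacobi map}
Put
$$J^p(X)=(\R\otimes H^{p-1,p})/\phi(H^{p,p-1}).$$
Under Poincar\'e duality this is the intermediate Jacobian of \cite{ACM} modulo torsion. For $n=2p-1$ the construction goes back to \cite{MZ}. If $[Z]=0$, then $\cl(Z)$ and the long exact sequence of \eqref{eq:extension} define an element $\AJ(Z)\in J^p(X)$.

\begin{corollary}\label{cor:AJ}
Let $X$ be Lefschetz.
\begin{enumerate}
\item The image of $\AJ$ is the kernel of $\phi:J^p(X)\to\Lambda^2\otimes H^{p-2,p+1}$.
\item The algebraically trivial cycles map onto the image $J^p_{\rm alg}(X)$ of the real vector space $\R\otimes(K^{p-1,p}_0)^+$.
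\item The induced map $\Griff^2(X)\to J^2(X)/J^2_{\rm alg}(X)$ is injective.
\end{enumerate}
\end{corollary}
\begin{proof}
The equivalence of Proposition \ref{prop:formal} preserves the filtration by degree in $\Lambda$. So it identifies $\AJ$ with the projection to the summand $K^{p-1,p}_1\subset J^p(X)$. This gives (1), and (2) follows from Theorem \ref{thm:criterion}. For $p=2$ the only other summand in Theorem \ref{thm:main} comes from $K^{0,2}_2$, a quotient of $\Lambda^2\otimes H^{0,2}$. It equals $\R\wedge\R\wedge K^{0,2}_0$ and contributes nothing by \eqref{eq:decomposable}.
\end{proof}

The complex analog of (3) is a conjecture of Nori \cite{No}. In higher codimension (3) fails, see Theorem \ref{thm:generic}.

\subsection{The quintic threefold}
The Newton simplex of a quintic in $\tp^4$ has $126$ lattice points, exactly one of them interior. By a \emph{star triangulation} we mean a regular unimodular triangulation all of whose maximal simplices contain the interior point. One is obtained by coning the standard triangulation of the boundary.

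\begin{theorem}\label{thm:quintic}
Let $X\subset\tp^4$ be a tropical quintic dual to a star triangulation, with coefficients linearly independent over $\Q$. Then $\dim\Griff^2(X)=\binom{101}2=5050$.
\end{theorem}
\begin{proof}
The quintics dual to the given triangulation are parametrized by an open cone of coefficient vectors $c\in\R^{126}$. They have the same cohomology, with $\dim H^{0,3}=1$ and $\dim H^{1,2}=\dim H^{2,1}=101$ by \cite{IKMZ}. Their vertices depend linearly on $c$, so their eigenwaves are $\phi_c=\sum c_iN_i$ for fixed commuting rational operators $N_i$. For our $X$, the kernel of $\phi$ on $H$ is the common kernel of the $N_i$. On $H^{2,1}$ this is zero, because $\phi_c:H^{2,1}\to H^{1,2}$ is bijective for rational $c$ in the cone \cite[\S7]{MZ}.

We claim that $\phi$ is also injective on $H^{1,2}$. Let $P$ be the closure of the bounded component of $\R^4\smallsetminus X$. It is the polytope of an ample real divisor $D_c$ on a smooth toric fourfold. A general anticanonical divisor $Y$ of that fourfold is the mirror quintic, and the toric divisors span $H^2(Y;\Q)\cong\Q^{101}$ \cite{Ba}. The form $\Omega\in H^{3,0}$ Poincar\'e dual to the sphere $\partial P$ restricts to the lattice volume form on each facet of $P$. Hence $\langle\phi_c^3\Omega,\partial P\rangle$ is, up to sign, the normalized lattice volume of $\partial P$:
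$$\langle\phi_c^3\,\Omega,\partial P\rangle=\pm D_c^3\cdot Y.$$

Suppose that $u\in\Q^{126}$ and $\phi_u$ vanishes on $H^{1,2}$. Differentiating this polynomial identity along $u$ gives $D_u\cdot D_c^2\cdot Y=0$ for all $c$. By hard Lefschetz on $Y$ it follows that $D_u|_Y=0$. So the map $u\mapsto\phi_u|_{H^{1,2}}$ has rank at least $101$, and it is onto the dual of $H^{1,2}$. The claim follows.

Thus $K^{1,2}_0=0$, and $\phi$ embeds $H^{1,2}$ in $\R\otimes H^{0,3}\cong\R$. The kernel of $\R\otimes H^{1,2}\to\ext^2\R$ consists of the symmetric tensors, so it is $\Sym^2H^{1,2}$. By Corollary \ref{cor:AJ},
$$\Griff^2(X)\cong\Sym^2H^{1,2}\big/\phi(H^{2,1}),$$
which has dimension $5151-101=5050$.
\end{proof}

\begin{remark}
The Griffiths group of a very general complex quintic has infinite rank by a theorem of Clemens \cite{Cl}. Corollary \ref{cor:finite} shows that countably infinite rank never occurs on a smooth projective tropical variety.
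\end{remark}

\section{Abelian varieties}\label{sec:abelian}

\subsection{A product of three circles}
The Griffiths group of a complex projective variety is countable. The tropical one need not be.

\begin{proposition}\label{prop:circles}
Let $X$ be the product of three circles of lengths $\gamma_1$, $\gamma_2$ and $\gamma_3=\gamma_1+\gamma_2$, with $\gamma_1/\gamma_2$ irrational. Then $\Griff^2(X)$ is uncountable.
\end{proposition}
\begin{proof}
Take $\Gamma=\Q\gamma_1+\Q\gamma_2$. The tensor product of the first cohomology groups of the circles is a $\phi$-stable direct summand of $H$, and we work inside it. Its parts of type $(1,2)$ and $(2,1)$ have the bases
$$e_1=x_1y_2y_3,\quad e_2=y_1x_2y_3,\quad e_3=y_1y_2x_3,$$
$$f_1=y_1x_2x_3,\quad f_2=x_1y_2x_3,\quad f_3=x_1x_2y_3.$$
We have $\phi(e_i)=\gamma_i\otimes y_1y_2y_3$, and $\phi(f_i)=\gamma_j\otimes e_k+\gamma_k\otimes e_j$ for $\{i,j,k\}=\{1,2,3\}$. So the corresponding summand of $M^{1,2}_0$ is spanned by $\xi=e_1+e_2-e_3$.

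If $\xi$ were in $M^+$, we would have $\gamma\wedge\xi=0$ for some $\gamma>0$. That is, $\gamma\otimes\xi=\phi(\sum c_if_i)$ with $c_i\in\Q$. Comparing the coefficients of $e_1,e_2,e_3$ gives
$$\gamma=c_2\gamma_1+(c_2+c_3)\gamma_2=(c_1+c_3)\gamma_1+c_1\gamma_2=-c_2\gamma_1-c_1\gamma_2.$$
Hence $c_1=c_2=0$ and $\gamma=0$, a contradiction. By Corollary \ref{cor:finite}, $\Griff^2(X)$ contains $\R/\Gamma$.
\end{proof}

\subsection{The generic abelian variety}
We say that $X=\R^g/Q\Z^g$, as in Example \ref{ex:torus}, is \emph{generic} if the entries $q_{ij}$ with $i\le j$ are linearly independent over $\Q$.

\begin{theorem}\label{thm:generic}
Let $X$ be a generic principally polarized tropical abelian variety of dimension $g$. The Griffiths group of $d$-dimensional cycles on $X$ is finite-dimensional. It is non-zero if and only if there are integers $2\le u<v$ with
$$g+2=u+(u+1)+\cdots+v\qquad\text{and}\qquad v-u\le d\le v-2.$$
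For $g\ne3$ all its elements are represented by cycles with $\AJ=0$.
\end{theorem}
\begin{proof}
Let $\Gamma$ be the span of the $q_{ij}$. The operators $N_{ij}$ in $\phi=\sum_{i\le j}q_{ij}\otimes N_{ij}$ are a basis of the abelian nilradical $\mathfrak u$ of the Siegel parabolic in $\mathfrak{sp}_{2g}$. Thus $\Gamma=\mathfrak u^*$, and $M=\bigoplus M^{a,b}_k$ is the Lie algebra cohomology $H^\bullet(\mathfrak u;H)$. The Levi factor $\GL_g(\Q)$ acts on it. We have
$$H=\bigoplus_{c=0}^g\ \bigoplus_{l=0}^cL^lV_c,$$
where $V_c$ is the irreducible representation formed by the primitive classes of degree $g-c$. We first treat a single $V_c$.

Give $y_i$ the weight $\epsilon_i$ and $x_i$ the weight $-\epsilon_i$. Take as positive roots the $\epsilon_j-\epsilon_i$ with $i<j$ and the roots $\epsilon_i+\epsilon_j$ of $\mathfrak u$. Their half-sum is $\varrho=(1,2,\dots,g)$, and $V_c$ has highest weight $\lambda=\epsilon_{c+1}+\cdots+\epsilon_g$. By Kostant's theorem \cite[Theorem 5.14]{Ko}, $H^\bullet(\mathfrak u;V_c)$ is a direct sum of irreducible $\GL_g$-modules, one for each Weyl group element $w$ such that $w\varrho$ has increasing coordinates. This module is generated by the class of $\bigwedge_\alpha e_\alpha^*\otimes v_{w\lambda}$. Here $v_{w\lambda}$ has weight $w\lambda$, and $e_\alpha$ runs over the root vectors of $\mathfrak u$ with $(\alpha,w\varrho)<0$.

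Explicitly, these $w$ correspond to subsets $I\subset\{1,\dots,g\}$. Change the signs of the elements of $I$ in the list $1,\dots,g$, and sort the result as $z_1<\cdots<z_g$. The generator is
$$\xi_I=\bigwedge_{i\le j,\ z_i+z_j<0}q_{ij}\ \otimes\prod_{z_i<-c}x_i\prod_{z_i>c}y_i\ \in\ M^{t,\,g-c-t}_k,$$
where $k=\sum_{i\in I}i$ and $t$ is the number of elements of $I$ greater than $c$. Let $U_I$ be the module it generates.

\emph{Polarized classes.} If $I\ne\emptyset$ then $z_1<0$, so $q_{11}\wedge\xi_I=0$. An element of $\GL_g(\Q)$ takes $q_{11}$ to $\sum a_ia_jq_{ij}$ for some non-zero $a\in\Q^g$, and this is a positive real number. So every translate of $\xi_I$ is a polarized system of length one, and $U_I\subset M^+$. Hence $M_k^+=M_k$ for $k\ge1$. Classes with $k=0$ enter Corollary \ref{cor:finite} only for $s=1$, which forces $g-c=1$. They are then spanned by the polarized system $y_1,\dots,y_g$. So the second sum in Corollary \ref{cor:finite} vanishes, and
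\begin{equation}\label{eq:indecomposable}
\Griff^p(X)\cong\bigoplus_{s=1}^pM^{p-s,p}_s\big/\,\Gamma\wedge M^{p-s,p}_{s-1}.
\end{equation}

\emph{Indecomposable classes.} Suppose there is $i\ge0$ with $i\ne c$, $i\notin I$ and $i+1\in I$. Let $I'$ be obtained from $I$ by replacing $i+1$ with $i$, or by deleting $1$ if $i=0$. The entries $-(i+1)$ and $i$ of the sorted list become $-i$ and $i+1$ and keep their places. For $i=0$ the entry $-1$ becomes $1$. This removes exactly one factor from the wedge product in $\xi_I$. Since $i\ne c$, it does not change the monomial in $x$ and $y$. So $\xi_I\in\Gamma\wedge\xi_{I'}$, and $U_I\subset\Gamma\wedge M$.

If there is no such $i$, then $I=\{c+1,\dots,c+t\}$ for some $t\ge0$. Among the subsets with a given $t$ this one has the smallest degree, namely $k=tc+t(t+1)/2$. Multiplication by $\Gamma$ preserves $t$. So exactly these $U_I$ survive in $M/(\Gamma\wedge M)$.

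\emph{Counting.} For such $I$ the summand $L^lU_I$ has type $(t+l,\,g-c-t+l)$. It occurs in \eqref{eq:indecomposable} precisely when
$$s=g-c-2t=tc+\frac{t(t+1)}2\ge1.$$
This says that $t\ge1$ and $g+2=(c+2)+(c+3)+\cdots+(c+t+2)$. The corresponding cycles have dimension $d=c+t-l$, where $0\le l\le c$. Setting $u=c+2$ and $v=c+t+2$ gives the stated conditions. Finally, $s=1$ only if $t=1$ and $c=0$, that is, if $g=3$. The summands with $s\ge2$ are killed by $\AJ$.
\end{proof}

\begin{example}
For $d=1$ the condition says that $g$ is odd and at least $3$. So on a generic abelian variety of even dimension, homologous tropical curves are algebraically equivalent with rational coefficients. For $g\le100$, the Griffiths groups vanish in all dimensions exactly when $g=1,2,4,6,8,14,26,30,62$.
\end{example}

\begin{example}
For $g=3$ the only summand has $c=0$ and $I=\{1\}$. Its highest weight is $(-3,1,1)$, so $\Griff^2(X)$ is the $15$-dimensional space of ternary quartics. This matches the theorem of Collino and Pirola \cite{CP} that the infinitesimal invariant of the Ceresa cycle of a complex plane quartic is its equation.
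\end{example}

\begin{remark}
The first non-zero cases of Theorem \ref{thm:generic} are $g=3$, $d=1$ and $g=5$, $d=1,2$. In these cases non-torsion classes on the very general complex abelian variety were found by Ceresa \cite{Ce} and Fakhruddin \cite{Fa}. We make no claim that our cycles lift to algebraic ones. It would be interesting to know whether the complex Griffiths group is non-torsion for all the pairs $(g,d)$ in the theorem.
\end{remark}

\end{document}
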